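# The two-dimensional stochastic porous medium equation with white noise: renormalization by logarithmic diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** The equation $\partial_t\rho=\Delta\phi(\rho)+\xi$, with $\xi$ a space-time white noise, is quasilinear and scaling-critical in dimension two. We determine the limit of its lattice regularization for every nonconstant nondecreasing $\phi$, with no continuity, ellipticity or growth assumption. When the noise intensity is $4\pi q/\log N$, the limit solves $\partial_t\bar\rho=\Delta\phi_q(\bar\rho)$, where $\partial_s\phi_s=\phi_s''/(2\phi_s')$ and $\phi_0=\phi$. This holds for every $q>0$. We also identify the local statistics for strictly increasing $\phi$, and the Gaussian fluctuations for uniformly elliptic $\phi$. For asymptotic power laws the results apply without attenuating the noise, and give exact logarithmic corrections to diffusive scaling. For the Bak–Tang–Wiesenfeld sandpile nonlinearity, the renormalized nonlinearity is an arctangent.

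## 1. The problem and previous results

The equation $\partial_t\rho=\Delta\phi(\rho)+\xi$ models interface growth and self-organized criticality. In dimension two, even the linear solution is not a function, so $\phi(\rho)$ is undefined. The problem is to find the limit of the regularized equation. The best previous results I know are the following.

* **Dimension one.** White noise is treated by Dareiotis, Gerencsér and Gess [DGG]. Baňas, Gess and Neuß [BGN] derive the equation from the weakly driven Zhang sandpile. They treat the Bak–Tang–Wiesenfeld (BTW) nonlinearity only without noise. For $d=2$ they report simulations indicating a nontrivial limit, and note that renormalization may be necessary.
* **Quasilinear singular equations.** The theories of Otto–Weber [OW] and Gerencsér–Hairer [GH] require ellipticity and subcriticality, so they do not apply.
* **Critical equations.** Limits are known for heat equations with attenuated multiplicative noise [CSZ, DGu, DGr]. They are also known for Burgers-type equations with an explicit Gaussian invariant measure [CMT, DDS]. All these equations are semilinear.
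* **Physics.** Antonov and Vasil'ev [AV] showed that the model has infinitely many couplings, all marginal in $d=2$. Bernard, Fedorenko, Le Doussal and Rosso [BFLR] wrote its one-loop renormalization flow as a logarithmic diffusion equation and studied the fixed points. These computations are not rigorous.

We prove that this one-loop flow gives the exact limit in dimension two. To my knowledge, no two-dimensional limit theorem was previously known for any non-affine $\phi$.

**Origin of the method.** Cerrai and Xi [CX] study wave equations with friction $\gamma(u)$ and trace-class noise. Their key step is to write $\gamma(u)\partial_tu=\partial_tg(u)$. This makes the dynamics monotone in a weak norm and absorbs the noise-induced drift. Their limit equation for $\rho=g(u)$ has the form above, with $\phi=g^{-1}$.

In our setting the noise-induced drift for $u$ has size $N^2/\log N$. We therefore keep the pair $(\rho,u)$, which satisfies a linear conservation law and a monotone pointwise relation. Monotonicity in $H^{-1}$, which goes back to Brezis [B], gives a stability estimate that survives at criticality. It then suffices to construct one approximate solution. We do this scale by scale, in the spirit of Minty's and Tartar's test function methods. The idea of a martingale indexed by logarithmic scale comes from Dunlap and Gu [DGu].

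## 2. Results

Let $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ and $\mathbb T_N=N^{-1}\mathbb Z^2/\mathbb Z^2$. Put $\langle v,v'\rangle=N^{-2}\sum_xv(x)v'(x)$, with norm $\|\cdot\|$. Let
$$\Delta_Nv(x)=N^2\sum_{y\sim x}(v(y)-v(x)),$$
and let $\nabla_N$ be the forward difference gradient.

For $k\in\mathbb Z^2\cap(-N/2,N/2]^2$, the function $e_k=e^{2\pi ik\cdot x}$ satisfies $-\Delta_Ne_k=\lambda_ke_k$, where $16|k|^2\le\lambda_k\le4\pi^2|k|^2$. Set
$$\|v\|_{-1}^2=|\hat v(0)|^2+\sum_{k\ne0}\lambda_k^{-1}|\hat v(k)|^2 .$$

Let $W(t,x)=Nw_x(t)$, with independent standard Brownian motions $w_x$. Fix $q,T>0$ and consider
$$d\rho_N=\big(\Delta_N\phi^N(\rho_N)+f\big)dt+\delta\,dW,\qquad \delta^2=\frac{4\pi q}{\log N}.\tag{1}$$

**Standing assumptions.**

* The functions $\phi^N:\mathbb R\to\mathbb R$ are nondecreasing. They converge to a nonconstant nondecreasing $\phi:\mathbb R\to\mathbb R$ at its continuity points. One may take $\phi^N=\phi$.
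* The source $f(t,x)$ is smooth.
* The initial data are deterministic, and $\|\rho_N(0)-\rho_0\|_{-1}\to0$ for a smooth $\rho_0$.

The drift in (1) is measurable and locally bounded, and the noise is additive and nondegenerate. So (1) has a unique strong solution up to explosion [V]. With $y(t)=\rho_N(0)+\int_0^tf+\delta W(t)$, monotonicity gives
$$\tfrac12\tfrac d{dt}\|\rho_N-y\|_{-1}^2\le-\langle\phi^N(y),\rho_N-y\rangle,$$
which excludes explosion.

**Proposition 1 (the flow).** *There is a unique smooth function $\phi_s(r)$ on $(0,\infty)\times\mathbb R$ such that $\phi_s'>0$, $\phi_s\to\phi$ at continuity points as $s\downarrow0$, and*
$$\partial_s\phi_s=\frac{\phi_s''}{2\phi_s'},\qquad |\sigma_s'|\le s^{-1/2},\quad\text{where }\sigma_s=(\phi_s')^{-1/2}.\tag{2}$$
*It satisfies $\inf\phi<\phi_s<\sup\phi$ and*
$$(\phi_s(r)-\phi(r'))(r'-r)\le s\qquad(r,r'\in\mathbb R).\tag{3}$$
*The martingale $(\Xi^r_s)_{s<q}$ defined by*
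$$d\Xi_s=\sigma_{q-s}(\Xi_s)\,dB_s,\qquad\Xi_0=r,$$
*is bounded in $L^1$, locally uniformly in $r$. Hence it has an almost sure limit $\Xi_q^r$. If $\phi(\pm\infty)=\pm\infty$, then $\Xi^r_q$ has mean $r$ and is not constant.*

The diffusivity $b=\phi_s'$ thus solves the logarithmic diffusion equation $\partial_sb=\frac12(\log b)''$. Equation (2) is also curve shortening flow in the Minkowski plane, and the bound on $\sigma_s'$ is a curvature bound. Without such a condition that flow can be nonunique [H].

Let $\bar\rho$ be the smooth solution on $[0,T]\times\mathbb T^2$ of
$$\partial_t\bar\rho=\Delta\phi_q(\bar\rho)+f,\qquad\bar\rho(0)=\rho_0.\tag{4}$$
It exists and is unique, because the maximum principle makes (4) uniformly parabolic [LSU].

**Theorem A (macroscopic limit).** *Under the standing assumptions,*
$$\sup_{t\le T}\|\rho_N(t)-\bar\rho(t)\|_{-1}\to0\quad\text{in probability}.$$

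**Theorem B (local statistics).** *Suppose $\phi$ is strictly increasing. For every bounded Lipschitz $G$, in probability,*
$$\int_0^TN^{-2}\sum_{x\in\mathbb T_N}G(t,x,\rho_N(t,x))\,dt\ \longrightarrow\ \int_0^T\!\!\int_{\mathbb T^2}\mathbb E\,G\big(t,x,\Xi_q^{\bar\rho(t,x)}\big)\,dx\,dt .$$

**Theorem C (fluctuations).** *Suppose that $\phi^N\in C^1$, that $0<a_0\le(\phi^N)'\le a_1$, and that $(\phi^N)'$ converges locally uniformly on $\mathbb R\setminus\{0\}$. Then $\delta^{-1}(\rho_N-\mathbb E\rho_N)$, tested against finitely many smooth functions at finitely many times, converges in law to the solution of*
$$\partial_tU=\Delta\big(\phi_q'(\bar\rho)U\big)+\xi,\qquad U(0)=0 .$$

Because $\phi^N$ may depend on $N$, these theorems also cover the following model, which has no small parameter:
$$d\eta_x=\sum_{y\sim x}\big(V(\eta_y)-V(\eta_x)\big)dt+dw_x,\qquad x\in(\mathbb Z/N\mathbb Z)^2.\tag{5}$$

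**Corollary D (unattenuated noise).** *Let $V$ be nondecreasing, with $V(r)/|r|^m\to\pm c_\pm$ as $r\to\pm\infty$, where $m\ge0$ and $c_\pm>0$. Put $\phi(r)=\pm c_\pm|r|^m$ for $\pm r>0$, $\phi(0)=0$, and*
$$A_N=\Big(\frac{\log N}{4\pi}\Big)^{\frac1{m+1}},\qquad\rho_N(t,x)=A_N^{-1}\,\eta_{Nx}\big(N^2A_N^{1-m}t\big).$$
*If $\rho_N(0)$ converges as above, then Theorem A holds with $q=1$ and $f=0$. So does Theorem B when $m>0$. In particular:*

1. *Macroscopic profiles evolve on the time scale $N^2(\log N)^{(1-m)/(1+m)}$. If $m>0$ and $\eta(0)=0$, the space-time empirical law of $\eta/A_N$ on this time scale has a nondegenerate limit.*
2. *For the BTW nonlinearity $V(r)=\operatorname{sgn}(r)1_{|r|>1}$, the limit equation is*
$$\partial_t\bar\rho=\frac2\pi\,\Delta\arctan\frac{2\bar\rho}\pi .$$
3. *For the Zhang nonlinearity $V(r)=r1_{|r|>1}$ and uniformly bounded deterministic initial data, let $\eta^{\rm lin}$ solve (5) with $V(r)=r$ and the same data and noise. Then $\sup_{t\le T}\|(\eta-\eta^{\rm lin})_{N\cdot}(N^2t)\|_{-1}\to0$ in probability.*

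Items 2 and 3 concern the continuous-time, periodic, Gaussian versions of the sandpile models in [BGN]. We do not treat their discrete-time Dirichlet versions. We also do not prove a fluctuation theorem for general degenerate $\phi$.

## 3. Proof of Proposition 1

**The inequality (3).** Any solution with the stated properties satisfies $|\partial_s\phi_s|=|\sigma_s'|/\sigma_s\le\sqrt{\phi_s'/s}$. Hence, for $\alpha>0$,
$$\frac d{ds}\phi_s(r'-\alpha\sqrt s)\le\frac1{\sqrt s}\Big(\sqrt{\phi_s'}-\frac\alpha2\phi_s'\Big)\le\frac1{2\alpha\sqrt s}.$$
If $r'$ is a continuity point of $\phi$, then $\limsup_{s\downarrow0}\phi_s(r'-\alpha\sqrt s)\le\phi(r')$. Integrating gives
$$\phi_s(r'-\alpha\sqrt s)\le\phi(r')+\sqrt s/\alpha .$$
This is (3) for $r<r'$. Other $r'$ are approached from the left, and the case $r>r'$ is symmetric.

Letting $r'\to\pm\infty$ gives $\inf\phi\le\phi_s\le\sup\phi$. Both inequalities are strict, since $\phi_s'>0$.

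**Existence.** Choose smooth $\phi^{(k)}$ converging to $\phi$ at continuity points, with derivatives that are positive and are constant near $\pm\infty$. By [LSU, Ch. V], the equation $\partial_sb=\frac12(b'/b)'$ with datum $(\phi^{(k)})'$ has a smooth solution. It stays between the extremes of the datum, and its derivatives are bounded on bounded time intervals.

Set $\phi^{(k)}_s=\phi^{(k)}+\int_0^sb'/(2b)$. This function has derivative $b$ and solves the equation in (2). For $\sigma=b^{-1/2}$ and $p=\sigma'$ we compute
$$\partial_s\sigma=\tfrac12(\sigma^2\sigma''-\sigma\sigma'^2),\qquad\partial_sp=\tfrac12\sigma^2p''-\tfrac12p^3 .$$
The maximum principle gives $|p|\le s^{-1/2}$. So (3) holds for $\phi^{(k)}$, and the functions $\phi_s^{(k)}$ are locally bounded, uniformly in $k$.

Next,
$$\phi^{(k)}_s(r+1)-\phi^{(k)}_s(r)\ge\int_0^1\big(\sigma^{(k)}_s(r)+y/\sqrt s\big)^{-2}dy,$$
so $\sigma^{(k)}$ is locally bounded away from zero on $(0,\infty)\times\mathbb R$.

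For an upper bound, take continuity points $r_1<r_2$ with $\phi(r_1)<\phi(r_2)$. By (3),
$$\phi_s^{(k)}(r_2+R)-\phi_s^{(k)}(r_1-R)\ge\phi^{(k)}(r_2)-\phi^{(k)}(r_1)-2s/R .$$
For bounded $s$ and large $R$ and $k$, the right side is bounded below by a positive constant. Thus $\sigma_s^{(k)}\le C$ somewhere in $[r_1-R,r_2+R]$. The Lipschitz bound turns this into a local upper bound.

The equations for $b$ are therefore locally uniformly parabolic, uniformly in $k$. Interior Hölder and Schauder estimates give a subsequence of $\phi_s^{(k)}$ converging in $C^\infty_{\rm loc}$. The limit satisfies (2). It also satisfies (3) at continuity points $r'$, which gives the initial condition.

**The martingale.** Put $\Upsilon_s=\phi_{q-s}(\Xi_s)$. By Itô's formula and (2),
$$d\Upsilon_s=\sigma_{q-s}(\Xi_s)^{-1}dB_s .$$
The function $\sigma_s$ is Lipschitz in $r$. Since $|(1/\sigma_s)'|\le s^{-1/2}\phi_s'$, the function $1/\sigma_s$ is Lipschitz in $\phi_s(r)$. So $\Xi$ and $\Upsilon$ are square-integrable martingales on compact subintervals of $[0,q)$, with covariation $s$.

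For $i=1,2$, let $\Pi^i_s=(\Xi_s-r_i)(\Upsilon_s-\phi(r_i))$. Then $\Pi^i_s\ge-q$ by (3), and $\mathbb E\Pi_s^i=\Pi_0^i+s$. Hence $\Pi^1$ and $\Pi^2$ are bounded in $L^1$.

Up to a constant, $\Pi^1-\Pi^2$ equals $\alpha(\Xi-r_1)+\beta(\Upsilon-\phi(r_1))$, where $\alpha=\phi(r_2)-\phi(r_1)>0$ and $\beta=r_2-r_1>0$. The product of these two summands is at least $-\alpha\beta q$. So the absolute value of each is at most the absolute value of their sum plus $\sqrt{\alpha\beta q}$. This proves the $L^1$ bound for $\Xi$.

If $\phi(\pm\infty)=\pm\infty$, then (3) shows that $\Pi^1_s$ grows superlinearly in $|\Xi_s|$, uniformly in $s$. Then $\Xi$ is a uniformly integrable, nonconstant martingale, which proves the last assertion.

**Uniqueness.** Let $\hat\phi_s$ be another solution. Drive $\Xi^r$ and $\hat\Xi^{\hat r}$ by the same Brownian motion. The covariation of $\Xi-\hat\Xi$ and $\Upsilon-\hat\Upsilon$ has density $(\sigma-\hat\sigma)(\sigma^{-1}-\hat\sigma^{-1})\le0$. Therefore
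$$(r-\hat r)\big(\phi_q(r)-\hat\phi_q(\hat r)\big)\ge\mathbb E(\Xi_s-\hat\Xi_s)(\Upsilon_s-\hat\Upsilon_s)\ge-4(q-s).$$
The last step adds the inequalities (3) for the two flows at $r'=(\Xi_s+\hat\Xi_s)/2$. Let $s\uparrow q$, and then let $\hat r\to r$ from either side. This gives $\phi_q=\hat\phi_q$, and $q$ is arbitrary. ∎

If $\phi$ has slopes in $[a_0,a_1]\subset(0,\infty)$, the approximants can be chosen likewise. In that case $a_0\le\phi_s'\le a_1$.

## 4. A bounded approximate solution

We construct a pair $(\tilde\rho,\tilde u)$ that satisfies the conservation law with nearly the same noise and lies mostly near the graph of $\phi$. At each scale we add $(Z,aZ)$, where $Z$ solves a linear stochastic heat equation. Its diffusivity $a$ is chosen from the coarser scales.

The pair must also obey deterministic bounds. For bounded $\phi$, the comparison in Section 5 fails if $\tilde u$ leaves the range of $\phi$ even on a small set. We enforce these bounds by stopping.

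Fix $\varepsilon\in(0,q)$. A number $R=R(\varepsilon)\ge\|\bar\rho\|_\infty$ will be chosen in Lemma 3. Throughout, $N$ is large. Constants $C,c$ and terms $o(1)$ may depend on $\varepsilon$ and $R$, but are uniform in all other indices. Write $\bar u=\phi_q(\bar\rho)$.

### 4.1 Scales

Put
$$\Lambda=\log N,\quad L=\lceil e^{\Lambda^{1/5}}\rceil,\quad M=e^{\Lambda^{1/10}},\quad h=\frac{q\log L}\Lambda,\quad s_j=q-(j-1)h .$$
Let $n$ be the largest integer with $s_n\ge\varepsilon$. Then
$$h\sim q\Lambda^{-4/5},\qquad nh=q-\varepsilon+o(1),\qquad L^{n+1}\le L^2N^{1-\varepsilon/q}.$$

For $1\le j\le n$, let $P_j$ be the Fourier projection onto
$$S_j=\{k:\ M^2L^j<|k|\le M^{-2}L^{j+1}\}.$$
The processes $P_jW$ are independent. Since $\lambda_k^{-1}=(2\pi|k|)^{-2}+O(N^{-2})$, we have
$$\sum_{K<|k|\le K'}\lambda_k^{-1}=\frac1{2\pi}\log\frac{K'}K+O(1)\qquad(\tfrac12\le K\le K'\le N).$$
Consequently,
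$$\frac{\delta^2}2\sum_{k\in S_j}\lambda_k^{-1}=h\big(1+O(\Lambda^{-1/10})\big),\qquad\frac{\delta^2}2\sum_{0\ne k\notin\bigcup_jS_j}\lambda_k^{-1}=\varepsilon+o(1).\tag{6}$$

Partition $[0,T)\times\mathbb T^2$ into half-open *boxes of level $j$*, of duration $TL^{-2j}$ and side $L^{-j}$. These partitions are nested. A box $Q$ has lower corner $z_Q=(t_Q,x_Q)$ and final time $t_Q^+$.

Choose smooth cutoffs $0\le\chi_Q\le1$ as follows. In coordinates that make $Q$ a unit cube, $\chi_Q$ vanishes within distance $1/\Lambda$ of the complement of $Q$, and equals one at distance at least $2/\Lambda$ from it. We can arrange
$$|\nabla\chi_Q|\le C\Lambda L^j,\qquad|\nabla^2\chi_Q|+|\partial_t\chi_Q|\le C\Lambda^2L^{2j}.$$
The margins have spatial width $L^{-j}/\Lambda\gg1/N$.

### 4.2 Gaussian blocks

Let $a$ lie in the range of $\phi_s'(r)$ over $[\varepsilon,q]\times[-R,R]$. This range is a compact subset of $(0,\infty)$. For a box $Q$ of level $j$, define $Z=Z^{Q,a}$ and $H=\Delta_N^{-1}Z$ by
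$$dZ=a\Delta_NZ\,dt+\delta P_j\,dW,\qquad Z(t_Q)=0.$$
Then
$$dH=aZ\,dt+\delta\Delta_N^{-1}P_j\,dW.\tag{7}$$
We regard $Z$ and $H$ as trigonometric polynomials on all of $\mathbb T^2$. We have
$$\mathbb EZ(t,x)^2=\frac{\delta^2}{2a}\sum_{k\in S_j}\frac{1-e^{-2a\lambda_k(t-t_Q)}}{\lambda_k}\le\frac{2h}a .$$
Where $\chi_Q\ne0$, we have $\lambda_k(t-t_Q)\ge cM^4/\Lambda$. So (6) gives
$$\mathbb EZ(t,x)^2=\frac ha\big(1+O(\Lambda^{-1/10})\big)\qquad\text{if }\chi_Q(t,x)\neq0.\tag{8}$$

Consider the four quantities
$$\Lambda^{1/10}|Z(z)|,\qquad ML^{2j}|H(z)|,\qquad ML^j|\nabla H(z)|,\qquad M|Z(z)-Z(z')|.\tag{9}$$
Here $z,z'\in\overline Q$ differ by at most $TL^{-2j-2}$ in time and $2L^{-j-1}$ in space. Let $\kappa^{Q,a}$ be the first time $t$ at which one of these quantities reaches $1$ at points with time coordinates at most $t$. If there is no such time, put $\kappa^{Q,a}=t_Q^+$. This is a stopping time, and $\kappa^{Q,a}>t_Q$.

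**Lemma 2.** $\mathbb P(\kappa^{Q,a}<t_Q^+)\le C\exp(-c\Lambda^{3/5})$.

*Proof.* Summing over modes gives
$$\mathbb E|Z(t,x)-Z(t',x')|^2\le ChM^{-4}L^{2j+2}\big(|t-t'|+|x-x'|^2\big).$$
Also $\lambda_k\ge16M^4L^{2j}$ on $S_j$. So the four centered Gaussian fields in (9) have variances at most $Ch\Lambda^{1/5}$, $ChM^{-6}$, $ChM^{-2}$ and $ChM^{-2}$, respectively. Each of these is at most $C\Lambda^{-3/5}$.

In unit-cube coordinates the fields are $\frac12$-Hölder into $L^2(\Omega)$ with constant $CL$, on index sets of dimension at most six. Dudley's entropy bound shows that their expected suprema are at most $C\Lambda^{-3/10}\sqrt{\log L}=o(1)$. Gaussian concentration for suprema (the Borell–TIS inequality) gives the claim. ∎

### 4.3 A chain across scales

Let $[r]_R$ be the projection of $r$ onto $[-R,R]$. For boxes of level one, put $(X_Q,Y_Q)=(\bar\rho(z_Q),\bar u(z_Q))$. Recursively, for $Q$ of level $j$, put
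$$a_Q=\phi'_{s_j}([X_Q]_R),\qquad(Z_Q,H_Q,\kappa_Q)=(Z^{Q,a_Q},H^{Q,a_Q},\kappa^{Q,a_Q}).$$
For each child $Q'$ of $Q$, put
$$X_{Q'}=X_Q+Z_Q(z_{Q'}),\qquad Y_{Q'}=Y_Q+a_QZ_Q(z_{Q'}).$$

The variables $X_Q,Y_Q,a_Q$ are known at time $t_Q$. They depend only on $P_1W,\dots,P_{j-1}W$, and only on increments during the time interval of the level-one ancestor of $Q$. In particular, Lemma 2 applies to $\kappa_Q$ by conditioning.

For $z\in[0,T)\times\mathbb T_N$, let $Q_1\supset\dots\supset Q_n$ be the boxes containing $z$. Write $X_j,Y_j,a_j$ for their variables. Let $J$ be the largest $j\le n$ such that $|X_1|,\dots,|X_j|\le R$.

Call $z$ *regular* if $\chi_{Q_j}=1$ on $Q_{j+1}$ for all $j<n$. This is a deterministic condition. The proportion of points that are not regular is $O(n/\Lambda)=o(1)$.

**Lemma 3.** *One can choose $R=R(\varepsilon)$ so that, uniformly over regular $z$:*

(a) $\mathbb P(J<n)\le\varepsilon$.

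(b) *With probability $1-o(1)$, we have $|Y_j-\phi_{s_j}(X_j)|\le\Lambda^{-1/20}$ for all $j\le J$.*

(c) *$|\mathbb EG(X_n)-\mathbb EG(\Xi^{\bar\rho(z)}_{q-\varepsilon})|\le2\varepsilon+o(1)$, uniformly over $|G|\le1$ with a given Lipschitz constant.*

*Proof.* Let $D_j=X_{j+1}-X_j$. By (8), conditionally on $P_1W,\dots,P_{j-1}W$, this increment is centered Gaussian with variance
$$h\,\sigma_{s_j}([X_j]_R)^2\big(1+O(\Lambda^{-1/10})\big).\tag{10}$$

(a) By (2), $\sigma_s(r)^2\le C_\varepsilon(1+r^2)$ for $s\in[\varepsilon,q]$. So (10) is at most $2hC_\varepsilon(1+X_j^2)$. Gronwall's lemma bounds $\mathbb EX_n^2$ and $\mathbb E\Xi_{q-\varepsilon}^2$ independently of $R$. By Doob's inequality, we can choose $R$ so that each of the two processes leaves $(-R,R)$ with probability at most $\varepsilon$.

(b) Let $E_j=Y_j-\phi_{s_j}(X_j)$, so that $E_1=0$. For $j<J$, Taylor's formula and (2) give
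$$E_{j+1}-E_j=\tfrac12\phi''_{s_j}([X_j]_R)\Big(\frac h{a_j}-D_j^2\Big)+O\big(h^2+h|D_j|+|D_j|^3\big).$$
The first term on the right is defined for all $j<n$. It has conditional mean $O(h\Lambda^{-1/10})$ and conditional variance $O(h^2)$. Doob's inequality gives
$$\mathbb E\max_{j\le J}|E_j|\le C\big(nh\Lambda^{-1/10}+h\sqrt n+nh^{3/2}\big)\le C\Lambda^{-1/10}.$$
Now apply Markov's inequality.

(c) Consider the equation $d\Xi=\sigma_{q-s}([\Xi]_R)\,dB$ on $[0,q-\varepsilon]$, started at $\bar\rho(z)$. By (10) and the discrete Gronwall lemma, $X_n$ is within $o(1)$ in $L^2$ of its Euler scheme with step $h$, driven by the normalized increments $D_j$. The coefficient is Lipschitz in both variables, so the scheme converges. The solution agrees with $\Xi^{\bar\rho(z)}$ outside an event of probability at most $\varepsilon$. ∎

### 4.4 Stopping and assembling

Call a box $Q$ of level $j$ *admissible* if the following hold:

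* $|X_Q|\le R$;
* $|Y_Q-\phi_{s_j}(X_Q)|\le\Lambda^{-1/20}$;
* if $j>1$, the cutoff of the parent of $Q$ equals one on $Q$.

All boxes of level one are admissible. Define stopping times recursively by
$$\tau_Q=\begin{cases}t_Q\vee(\kappa_Q\wedge\tau_{\mathrm{parent}(Q)})&\text{if $Q$ is admissible},\\ t_Q&\text{otherwise},\end{cases}$$
with $\tau_{\rm parent}=T$ at level one. Let $\hat H_Q$ and $\hat Z_Q$ be $H_Q$ and $Z_Q$ stopped at $\tau_Q$.

Let $\beta=\langle W,1\rangle$, a standard Brownian motion, and let $T_N=T\wedge\inf\{t:|\beta(t)|\ge\delta^{-1/2}\}$. Then $\mathbb P(T_N=T)\to1$. The function
$$\bar\rho_N(t)=\rho_0+\langle\rho_N(0)-\rho_0,1\rangle+\delta\beta(t)+\int_0^t(\Delta_N\bar u+f)$$
equals $\bar\rho+o(1)$ uniformly for $t\le T_N$.

Define, summing over boxes of all levels,
$$\tilde\rho=\bar\rho_N+\Delta_N\sum_Q\chi_Q\hat H_Q,\qquad\tilde u=\bar u+\sum_Q\big(\chi_Qa_QZ_Q1_{t<\tau_Q}+\hat H_Q\,\partial_t\chi_Q\big).$$
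Put $\theta_j=\sum_{Q\text{ of level }j}\chi_Q1_{t<\tau_Q}$, which takes values in $[0,1]$. By (7), we have the exact identity
$$d\tilde\rho=(\Delta_N\tilde u+f)\,dt+\delta\,d\beta+\delta\sum_{j=1}^n\Delta_N\big(\theta_j\,\Delta_N^{-1}P_j\,dW\big).\tag{11}$$

Let $\mathbf Q$ be the product of $\mathbb P$ with the uniform probability measure on $[0,T)\times\mathbb T_N$.

**Lemma 4.** *The following hold, with deterministic errors $o(1)$.*

(i) $\sup_{t\le T_N}\|\tilde\rho-\bar\rho\|_{-1}=o(1)$.

(ii) *For $t<T_N$, the pair $(\tilde\rho,\tilde u)$ lies in a fixed compact set $\mathcal K\subset\mathbb R\times(\inf\phi,\sup\phi)$.*

(iii) *Outside a set of $\mathbf Q$-measure $o(1)$, we have $T_N=T$ and $(\tilde\rho,\tilde u)=(X_J,\phi_{s_J}(X_J))+o(1)$.*

(iv) *Outside a further set of $\mathbf Q$-measure at most $\varepsilon$, we have $J=n$ and $\theta_1=\dots=\theta_{n-1}=1$.*

*Proof.* For the stopped fields, all quantities in (9) are at most one. Thus $|\nabla_N(\chi_Q\hat H_Q)|\le C\Lambda L^{-j}/M$ at level $j$. Summing over levels proves (i).

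The discrete product rule gives
$$|\Delta_N(\chi_Q\hat H_Q)-\chi_Q\hat Z_Q|+|\hat H_Q\,\partial_t\chi_Q|\le C\Lambda^2M^{-1}1_Q .$$
Since $n\Lambda^2/M\to0$, at any $z=(t,x)$ with $t<T_N$ we obtain
$$\tilde\rho=X_1+\sum_j\chi_{Q_j}\hat Z_{Q_j}+o(1),\qquad\tilde u=Y_1+\sum_j\chi_{Q_j}a_j\hat Z_{Q_j}1_{t<\tau_{Q_j}}+o(1).$$

Let $I$ be the largest $j$ with $\tau_{Q_j}>t_{Q_j}$. Let $I'\le I$ be the largest $j$ with $\tau_{Q_j}>t$, and put $I'=1$ if there is none. Levels above $I$ contribute nothing to the first sum, and levels above $I'$ contribute nothing to the second.

If $\tau_{Q_{j+1}}>t_{Q_{j+1}}$, then $Q_{j+1}$ is admissible and $\tau_{Q_j}\ge\tau_{Q_{j+1}}$. By downward induction, $Q_1,\dots,Q_I$ are admissible and $\tau_{Q_1}\ge\dots\ge\tau_{Q_I}$. So for $j<I$ we have $\chi_{Q_j}(z)=1$ and $\hat Z_{Q_j}(z_{Q_{j+1}})=X_{j+1}-X_j$. The last bound in (9) then gives
$$|\hat Z_{Q_j}(z)-(X_{j+1}-X_j)|\le1/M\qquad(j<I).$$
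Both sums therefore telescope, up to an error $O(n/M)$ and a last term of size $O(\Lambda^{-1/10})$. Hence
$$\tilde\rho(z)=X_I+o(1),\qquad\tilde u(z)=Y_{I'}+o(1).$$
Since $Q_I$ and $Q_{I'}$ are admissible and $\inf\phi<\phi_s<\sup\phi$, this proves (ii).

Now let $z$ be regular. With probability $1-o(1)$, we have $T_N=T$, the event in Lemma 3(b) holds, and $\kappa_{Q_j}=t_{Q_j}^+$ for all $j\le n$. The last statement uses Lemma 2 and a union bound over the $n$ levels.

On this event, $\tau_{Q_j}=t^+_{Q_j}$ for $j\le J$, and $\tau_{Q_j}=t_{Q_j}$ for $j>J$. So $I=I'=J$, and $\theta_j(z)=1$ for $j<J$. This proves (iii), and Lemma 3(a) gives (iv). ∎

## 5. Proofs of Theorems A and B

### 5.1 The defect in the pointwise relation

Define
$$F_N(r,y)=\sup_{r'\in\mathbb R}\,(y-\phi^N(r'))(r'-r)\ge0 .$$
This is Fitzpatrick's function [F] minus $ry$. Put $u=\phi^N(\rho_N)$ and $v=\rho_N-\tilde\rho$. By definition,
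$$\mathcal D:=(u-\tilde u)\,v+F_N(\tilde\rho,\tilde u)\ge0 .$$

The set $\mathcal K$ is compact in $\mathbb R\times(\inf\phi,\sup\phi)$. So there is $R'$ such that, for large $N$ and $(r,y)\in\mathcal K$, the expression under the supremum is negative when $|r'|>R'$. On $[-R',R']$ the functions $\phi^N$ are uniformly bounded. Hence $F_N\le C$ on $\mathcal K$.

Every limit point $(r',y')$ of the graphs of $\phi^N$ satisfies $\phi(r'-)\le y'\le\phi(r'+)$. By taking one-sided limits, (3) remains true with such a $y'$ in place of $\phi(r')$. By compactness, $F_N(\tilde\rho,\tilde u)\le s_J+o(1)$ wherever Lemma 4(iii) holds.

Since $s_J\le q$ and $s_n=\varepsilon+o(1)$, we obtain
$$\mathbb E\int_0^{T_N}\langle F_N(\tilde\rho,\tilde u),1\rangle\,dt\le T(1+q)\varepsilon+o(1).\tag{12}$$

### 5.2 The defect in the noise

By (1) and (11), $v$ has spatial mean zero and
$$dv=\Delta_N(u-\tilde u)\,dt+\delta\,\mathcal A\,dW .$$
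Here $\mathcal Ae_0=0$, $\mathcal Ae_k=-\lambda_k^{-1}\Delta_N((1-\theta_j)e_k)$ for $k\in S_j$, and $\mathcal Ae_k=e_k$ for all other $k$.

We have $|e_k|=1$, $|\nabla_Ne_k|^2=\lambda_k$ and $|\nabla_N\theta_j|\le C\Lambda L^j$. So for $k\in S_j$,
$$\|\mathcal Ae_k\|_{-1}^2=\lambda_k^{-2}\big\|\nabla_N((1-\theta_j)e_k)\big\|^2\le2\lambda_k^{-1}\big(\|1-\theta_j\|^2+C\Lambda^2M^{-4}\big).$$
Use (6) and Lemma 4(iv), noting that level $n$ contributes only $O(h)$. This gives
$$\frac{\delta^2}2\,\mathbb E\int_0^T\sum_k\|\mathcal Ae_k\|_{-1}^2\,dt\le T(1+2q)\varepsilon+o(1).\tag{13}$$

### 5.3 Proof of Theorem A

By Itô's formula, the drift of $\frac12\|v\|_{-1}^2$ is
$$-\langle\mathcal D,1\rangle+\langle F_N(\tilde\rho,\tilde u),1\rangle+\frac{\delta^2}2\sum_k\|\mathcal Ae_k\|_{-1}^2 .$$
Also $\|v(0)\|_{-1}\to0$. Localization, Fatou's lemma, (12) and (13) give, uniformly over stopping times $\tau\le T_N$,
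$$\mathbb E\Big[\tfrac12\|v(\tau)\|_{-1}^2+\int_0^\tau\langle\mathcal D,1\rangle\,dt\Big]\le T(2+3q)\,\varepsilon+o(1).\tag{14}$$

Fix $\alpha>0$ and stop when $\|v\|_{-1}$ first reaches $\alpha$, or at $T_N$. With Lemma 4(i), we get
$$\limsup_N\mathbb P\Big(\sup_{t\le T}\|\rho_N-\bar\rho\|_{-1}>2\alpha\Big)\le\frac{2T(2+3q)\,\varepsilon}{\alpha^2}.$$
The left side does not depend on $\varepsilon$. Let $\varepsilon\downarrow0$. ∎

### 5.4 Proof of Theorem B

Assume $|G|\le1$, and fix $\alpha,K>0$. Since $\phi$ is strictly increasing,
$$c_*=\inf_{|r|\le K+3\alpha}\big(\phi(r+\alpha)-\phi(r)\big)>0.$$
Take $\varepsilon<c_*\alpha/4$. Consider a point at which Lemma 4(iii) and (iv) hold and $|X_n|\le K$. If $\rho_N\ge X_n+3\alpha$ there, then
$$u\ge\phi(X_n+2\alpha)-o(1),\qquad\tilde u\le\phi(X_n+\alpha)+\varepsilon/\alpha+o(1).$$
The first inequality follows from monotonicity and the convergence of $\phi^N$. The second follows from (3). Thus $\mathcal D\ge c_*\alpha$. The case $\rho_N\le X_n-3\alpha$ is symmetric.

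Lemma 3(c) and the $L^1$ bound in Proposition 1 give $\mathbf Q(|X_n|>K)\le2\varepsilon+C_1/K+o(1)$, with $C_1$ independent of $\varepsilon$. By (14) and Markov's inequality,
$$\limsup_N\mathbf Q\big(|\rho_N-X_n|\ge3\alpha\big)\le3\varepsilon+\frac{(2+3q)\varepsilon}{c_*\alpha}+\frac{C_1}K.\tag{15}$$

Now replace $\rho_N(t,x)$ by $X_n(t,x)$ in the integral in Theorem B. The contributions of the $L^2$ time intervals of level one are independent, and each is bounded by $TL^{-2}$. So the variance of the integral tends to zero. By Lemma 3(c), its mean is within $2T\varepsilon+o(1)$ of
$$\int_0^T\!\!\int_{\mathbb T^2}\mathbb E\,G\big(t,x,\Xi_{q-\varepsilon}^{\bar\rho(t,x)}\big)\,dx\,dt .$$
The replacement error is controlled by (15). Let $N\to\infty$, then $\varepsilon\downarrow0$, and finally $K\to\infty$ and $\alpha\downarrow0$. ∎

## 6. Proof of Theorem C

Fix a smooth test function $\zeta$. Since $T$ is arbitrary, we work at time $T$. Put $b=(\phi^N)'(\rho_N)$, and solve, path by path,
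$$\partial_t\psi+b\,\Delta_N\psi=0,\qquad\partial_t\bar\psi+\phi_q'(\bar\rho)\,\Delta\bar\psi=0,\qquad\psi(T)=\bar\psi(T)=\zeta .$$
Write $\|\cdot\|_p$ for the $L^p$ norm on $[0,T]\times\mathbb T_N$.

Differentiating (1) with respect to the noise shows that $\delta^{-1}\langle\rho_N(T),\zeta\rangle$ has Malliavin derivative $\psi$. The Gaussian Poincaré inequality gives
$$\mathbb E\Big|\delta^{-1}\langle\rho_N(T)-\mathbb E\rho_N(T),\zeta\rangle-\int_0^T\langle\bar\psi,dW\rangle\Big|^2\le\mathbb E\|\psi-\bar\psi\|_2^2.\tag{16}$$
These Wiener integrals converge jointly in law to the corresponding observables of $U$. So it suffices to show that the right side of (16) tends to zero.

**Step 1: a Meyers-type estimate.** We use Lamberton's theorem [L]. If $\mathcal L$ generates a symmetric Markov semigroup on a $\sigma$-finite measure space, then
$$\mathcal MF(t)=\mathcal L\int_0^te^{(t-t')\mathcal L}F(t')\,dt'$$
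is bounded on space-time $L^p$ for $1<p<\infty$.

Apply this to $a_1\Delta_N$ on the disjoint union of all the $\mathbb T_N$. This gives an $L^4$ bound that is uniform in $N$. The $L^2$ norm of $\mathcal M$ is at most one, as one checks mode by mode. By Riesz–Thorin interpolation, there is $p>2$ such that $(1-a_0/a_1)\|\mathcal M\|_{p\to p}$ is bounded by a constant less than one.

After reversing time,
$$\Delta_N\psi=e^{a_1t\Delta_N}\Delta_N\zeta-\mathcal M\big[(1-b/a_1)\Delta_N\psi\big].$$
Therefore, with a deterministic constant independent of $N$,
$$\|\Delta_N\psi\|_p+\|\partial_t\psi\|_p\le C.\tag{17}$$

**Step 2: $\Xi_q$ has no atom at zero.** We have $a_1^{-1}\le\sigma_s^2\le a_0^{-1}$. Given the past at time $s$, the increment $\Xi_q-\Xi_s$ is centered, with variance at least $(q-s)/a_1$ and fourth moment at most $C(q-s)^2$. It therefore takes each sign with conditional probability at least some $c>0$.

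Hence $\mathbb P(\Xi_q=0\mid\mathcal F_s)\le1-c$ for all $s<q$. Lévy's zero–one law gives $\mathbb P(\Xi_q=0)=0$.

**Step 3: linear response.** Let $f_1$ be smooth. Let $\rho_N^\alpha$ and $\bar\rho^\alpha$ solve (1) and (4) with source $f+\alpha f_1$. The quotient $y=(\rho_N^\alpha-\rho_N)/\alpha$ satisfies
$$\partial_ty=\Delta_N(b^\alpha y)+f_1,\qquad y(0)=0,\qquad b^\alpha=\int_0^1(\phi^N)'(\rho_N+\vartheta\alpha y)\,d\vartheta\in[a_0,a_1].$$
Its spatial mean is bounded. The $H^{-1}$ energy estimate for its mean-zero part gives $\|y\|_2\le C$, uniformly in $N$, $\alpha$ and the noise.

Differentiating $\langle y,\psi\rangle$ in time gives
$$\langle y(T),\zeta\rangle=\int_0^T\langle f_1,\psi\rangle\,dt+\int_0^T\langle(b^\alpha-b)y,\Delta_N\psi\rangle\,dt.\tag{18}$$
By (17) and Hölder's inequality, the last term is at most $C\|b^\alpha-b\|_{p_*}$ in absolute value, where $p_*=2p/(p-2)$.

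By Theorem B and Step 2, for large $N$ the field $\rho_N$ lies in a fixed compact subset of $\mathbb R\setminus\{0\}$ with $\mathbf Q$-probability as close to one as we wish. The functions $(\phi^N)'$ are equicontinuous near such a set and uniformly bounded. Since $\|\alpha y\|_2\le C\alpha$,
$$\lim_{\alpha\downarrow0}\limsup_N\mathbb E\|b^\alpha-b\|_{p_*}=0.$$

By Theorem A, the left side of (18) converges in probability to $\alpha^{-1}\int(\bar\rho^\alpha-\bar\rho)(T)\,\zeta$. The continuum version of (18) shows that this equals $\iint f_1\bar\psi+O(\alpha)$. Letting $\alpha\downarrow0$, we conclude that
$$\int_0^T\langle f_1,\psi-\bar\psi\rangle\,dt\to0\quad\text{in probability}.$$

Finally, expand $\psi-\bar\psi$ in the functions $\cos(\pi lt/T)\,e_k(x)$. Each coefficient is bounded and tends to zero in probability. By (17), the tails of the expansion are uniformly small. Hence $\mathbb E\|\psi-\bar\psi\|_2^2\to0$. ∎

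## 7. Proof of Corollary D

By Brownian scaling, $\rho_N$ solves (1) with $f=0$ and
$$\phi^N(r)=A_N^{-m}V(A_Nr),\qquad\delta^2=A_N^{-(m+1)}=\frac{4\pi}{\log N}.$$
Moreover $\phi^N\to\phi$ at continuity points. This proves the main assertion. Item 1 then follows from the last statement of Proposition 1.

For item 2, we have $\phi=\operatorname{sgn}$. Consider
$$\phi_s(r)=\frac2\pi\arctan\frac{2r}{\pi s},\qquad\phi_s'(r)=\frac s{r^2+\pi^2s^2/4}.$$
Both $\partial_s\phi_s$ and $\phi_s''/(2\phi_s')$ equal $-r/(r^2+\pi^2s^2/4)$. Also $|\sigma_s'|\le s^{-1/2}$, and $\phi_s\to\operatorname{sgn}$ as $s\downarrow0$. By uniqueness, this is the flow of Proposition 1. As a solution of curve shortening flow, it appears in [H].

For item 3, we have $\phi_s(r)=r$ and $\bar\rho=0$, so $\Xi^0_1$ is a standard Gaussian. By Theorem B, the space-time proportion of points with $|\eta|\le1$, that is, with $|\rho_N|\le1/A_N$, tends to zero in probability.

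The difference $v(t,x)=(\eta-\eta^{\rm lin})_{Nx}(N^2t)$ solves $\partial_tv=\Delta_N(v+e)$ with $v(0)=0$, where $|e|=|V(\eta)-\eta|\le1_{|\eta|\le1}$. Therefore
$$\sup_{t\le T}\|v(t)\|_{-1}^2\le\int_0^T\|e\|^2\,dt\to0\quad\text{in probability}.\qquad∎$$
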